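\documentclass[12pt,oneside]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\nn}{\mathbf{n}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\FR}{FR}
\DeclareMathOperator{\dv}{div}

\title{Spectral synthesis on arbitrary convex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 42B10; Secondary 42B20, 52A20, 52A27}
\keywords{spectral synthesis, convex bodies, Macbeath regions, Fourier ratio}

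\begin{document}

\begin{abstract}
Let $\sigma$ be surface measure on the boundary of a convex body in $\R^n$. With no assumption of smoothness, curvature or finite type, we prove that for every $2<p<\infty$,
$$\int_{\R^n}|\widehat\sigma|^p\asymp\int W_p\,d\sigma,
\qquad W_p(x)=\int_0^{1/2}a(x,t)^{p-2}\frac{dt}{t^2},$$
where $a(x,t)$ measures the area around $x$ on which the surface is flat to within $t$. The pointwise cap estimate that gives the upper bound for smooth surfaces of finite type is false in this generality. We deduce that a convex surface carries a nonzero continuous density with Fourier transform in $L^p$ if and only if $W_p$ is integrable near some point, and that an integrable density with Fourier transform in $L^p$ vanishes almost everywhere on $\{W_p=\infty\}$. In dimensions two and three we show that the Fourier ratio exponent of $\sigma$ equals $\frac{n-1}{2}$ minus the exponent of approximation by polytopes. We also characterize optimal average decay in $L^p$ by an integral of the Gaussian curvature when $(n-3)(p-2)<2$.
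\end{abstract}

\maketitle

\section{Introduction}

Which feature of a surface decides whether the Fourier transform of its surface measure is in $L^p$? Consider the unit circle and the curve $x_1^6+x_2^6=1$. Both are analytic, strictly convex and of dimension one, and both have positive curvature outside a finite set. Yet the Fourier transform of arc length is in $L^p(\R^2)$ for $p>4$ on the first curve and only for $p>7$ on the second. Four flat points move the threshold. A general convex surface may have a dense set of flat points, edges and corners, and our purpose is to find the quantity that accounts for all of them.

The question belongs to the uniqueness theory that begins with Agmon and H\"ormander \cite{AH76}. Agranovsky and Narayanan \cite{AN04} showed that a $d$-dimensional $C^1$ submanifold of $\R^n$ carries no nonzero distribution with Fourier transform in $L^p$ for $p\leq\frac{2n}{d}$, and Senthil Raani \cite{SR14} treated fractal sets. Vanishing statements of this kind are known as spectral synthesis results. Guo \cite{Guo93} found the exact threshold for smooth hypersurfaces whose second fundamental form has constant rank. Deodhar and Iosevich \cite{DI26} improved the dimension bound by means of a complexity parameter $\kappa$, and proved that their bound is the best that can be stated in terms of dimension and $\kappa$. They point out that these two numbers need not determine the threshold of a given set. Indeed, both curves above have $\kappa=0$.

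For convex surfaces the expected answer involves caps. Bruna, Nagel and Wainger \cite{BNW88} proved that on a smooth convex surface of finite type, $|\widehat\sigma(\xi)|$ is bounded by the area of the two caps of width $|\xi|^{-1}$ perpendicular to $\xi$. In the plane an estimate of this kind holds without smoothness, by a theorem of Podkorytov \cite{Pod91}, and $L^p$ averages were studied in \cite{BRT98}. In higher dimensions the pointwise estimate fails. For the lens formed by two balls of different radii in $\R^n$, $n\geq4$, all these caps have area $O(|\xi|^{-\frac{n-1}{2}})$. The projection of $\sigma$ onto the axis has a density with a jump, so $|\widehat\sigma(\xi)|$ is of order $|\xi|^{-1}$ along the axis.

Two substitutes are known. Brandolini, Hofmann and Iosevich \cite{BHI03} obtained the sharp $L^2$ average decay for every convex body, and this rate is the same for all bodies. Greenblatt \cite{Gre24} showed that for $C^2$ convex surfaces, uniform cap bounds give uniform decay of any order less than one. We prove that the cap estimate holds in $L^p$ norm for every convex body and every $2<p<\infty$, and that it can be reversed.

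\subsection{The flatness potential}

Let $n\geq2$, let $B$ be the closed unit ball of $\R^n$, and let $K$ be a convex body. After a translation and a dilation we may assume that $B\subset K\subset\Lambda B$ for some $\Lambda\geq1$. Let $\sigma$ be surface measure on $\partial K$, write $|E|$ for Lebesgue measure, and put $\widehat\mu(\xi)=\int e^{-2\pi iy\cdot\xi}d\mu(y)$. The constants in $\lesssim$ and $\asymp$ may depend on $n$, $\Lambda$, the exponents and fixed auxiliary functions, but not otherwise on $K$.

For $z$ in the interior of $K$, let
$$M_z=(K-z)\cap(z-K).$$
The set $z+M_z$ is the Macbeath region at $z$, the largest subset of $K$ that is symmetric about $z$.

\begin{definition}
For $x\in\partial K$ and $0<t\leq\frac12$, put $M(x,t)=M_{(1-t)x}$ and $a(x,t)=t^{-1}|M(x,t)|$. Define
$$A_p(t)=\int_{\partial K}a(x,t)^{p-2}d\sigma(x)
\quad\text{and}\quad
W_p(x)=\int_0^{1/2}a(x,t)^{p-2}\frac{dt}{t^2}.$$
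\end{definition}

The body $M(x,t)$ has thickness comparable to $t$, and Lemma~\ref{lem:patch} shows that $a(x,t)$ is comparable to the area of $\partial K\cap(x+M(x,t))$. On a sphere $a(x,t)\asymp t^{\frac{n-1}{2}}$, so $W_p$ is finite exactly when $p>\frac{2n}{n-1}$. Inside a facet of a polytope, $W_p$ is infinite for every $p$.

\subsection{The norm formula and the synthesis criterion}

\begin{theorem}\label{thm:norm}
Let $2<p<\infty$ and $s<p-2$. For every convex body $K$ as above and every $R\geq4$,
\begin{equation}\label{eq:norm}
\int_{|\xi|\leq R}|\widehat\sigma(\xi)|^p(1+|\xi|)^sd\xi
\asymp\int_{1/R}^{1/2}A_p(t)\frac{dt}{t^{2+s}}.
\end{equation}
In particular, $\|\widehat\sigma\|_p^p\asymp\int W_p\,d\sigma$, and $\widehat\sigma\in L^p(\R^n)$ if and only if $W_p\in L^1(\sigma)$.
\end{theorem}

There is no loss in \eqref{eq:norm}, so it decides the critical exponent too. The potential also governs the densities that the surface can carry.

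\begin{theorem}\label{thm:synthesis}
Let $2<p<\infty$.
\begin{enumerate}
\item[(a)] If $f\in L^1(\sigma)$ and $\widehat{f\sigma}\in L^p(\R^n)$, then $f=0$ almost everywhere on $\{W_p=\infty\}$. If $f$ is also continuous, then $W_p$ is integrable near every point at which $f\ne0$.
\item[(b)] If $f$ is Lipschitz and $W_p$ is integrable on a neighborhood of $\supp f$ in $\partial K$, then $\widehat{f\sigma}\in L^p(\R^n)$.
\end{enumerate}
Hence there is a nonzero continuous $f$ on $\partial K$ with $\widehat{f\sigma}\in L^p(\R^n)$ if and only if $W_p$ is integrable on some nonempty open subset of $\partial K$.
\end{theorem}

The main point is the upper bound. We cut the surface into dyadic layers by their distance from the supporting hyperplane perpendicular to $\xi$, as is usual in this subject \cite{BNW88,Gre24}. Convexity permits only one integration by parts on each layer. On the layer at distance $\lambda|\xi|^{-1}$ this gains $\lambda^{-1}$, which by itself suffices only for $p>n$. However, what remains after the integration by parts is the Fourier transform of a measure dominated by area plus mean curvature. After an affine normalization, that measure gives mass $O(r^{n-2})$ to balls of radius $r$. Plancherel's theorem then improves the range to $p>2$ in every dimension.

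\subsection{The meaning of the complexity parameter}

Fix a nonnegative radial $\psi\in C_c^\infty$, supported in $B$, with integral one. The Fourier ratio of $\sigma$ \cite{ILPY25} and its exponent \cite{DI26} are
$$\FR(R)=R^{-\frac n2}
\frac{\|\widehat\sigma\,\widehat\psi(R^{-1}\cdot)\|_1}
{\|\widehat\sigma\,\widehat\psi(R^{-1}\cdot)\|_2}
\quad\text{and}\quad
\kappa=\liminf_{R\to\infty}\frac{-\log\FR(R)}{\log R}.$$
Convex geometry has its own measure of complexity. If $V(t)$ is the least number of vertices of a polytope within Hausdorff distance $t$ of $K$, the upper approximability of $K$ is
$$\omega(K)=\limsup_{t\to0}\frac{\log V(t)}{\log(1/t)}.$$

\begin{theorem}\label{thm:ratio}
For $R\geq4$ we have $\FR(R)\gtrsim R^{-\frac{n-1}{2}}A_1(R^{-1})$, and if $n\leq3$ we also have $\FR(R)\lesssim R^{-\frac{n-1}{2}}A_1(R^{-1})\log R$. Consequently
$$\kappa\leq\frac{n-1}{2}-\omega(K),$$
with equality when $n\leq3$.
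\end{theorem}

For $n\leq3$, the theorem of \cite{DI26} therefore says that $\widehat\sigma\notin L^p$ when $p<2+\frac{1}{\omega(K)}$. The same range follows from Theorem~\ref{thm:norm} and Jensen's inequality $A_p\gtrsim A_1^{2-p}$. Thus $\kappa$ counts the flat pieces of the surface, while the true threshold depends on the distribution of their sizes.

\section{Proof of the norm formula}

\subsection{Caps and Macbeath regions}

Let $h$ be the support function of $K$, so that $|\xi|\leq h(\xi)\leq\Lambda|\xi|$. Put
$$\ell_\xi(y)=h(\xi)-y\cdot\xi,\qquad
C_\xi=\{y\in K:\ell_\xi(y)\leq1\},\qquad
P_z=\{\xi:\ell_\xi(z)\leq1\}.$$
Here $C_\xi$ is the cap of width $|\xi|^{-1}$, and $P_z$ is the polar body of $K-z$. For interior points $z$, the conditions $z\in C_\xi$ and $\xi\in P_z$ are equivalent. The definitions give
\begin{equation}\label{eq:M}
M_z=\{v:|v\cdot\xi|\leq\ell_\xi(z)\text{ for all }\xi\},
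\qquad
\ell_\xi((1-t)x)=(1-t)\ell_\xi(x)+th(\xi).
\end{equation}
It follows that for $x\in\partial K$ and $0<t'\leq t\leq\frac12$,
\begin{equation}\label{eq:mono}
tB\subset M(x,t),\qquad tx\in M(x,t),\qquad
\tfrac{t'}{t}M(x,t)\subset M(x,t')\subset2M(x,t).
\end{equation}
In particular $A_p(t)\asymp A_p(t')$ when $t\asymp t'$, and $A_p(\frac12)\asymp1$. Taking $\xi$ normal to $K$ at $x$ in \eqref{eq:M} shows that $a(x,t)\lesssim1$.

Define $t(z)=\min_{\xi\neq0}\ell_\xi(z)/h(\xi)$. Every $z\neq0$ has the form $(1-t(z))x$ with $x\in\partial K$. In these coordinates $dz=(1-t)^{n-1}(x\cdot\nn)\,d\sigma\,dt$, where $\nn$ is the outer unit normal, so $dz\asymp d\sigma\,dt$ for $|t|\leq\frac12$. Hence, for fixed $0<c<c'\leq1$ and all $r\geq2$,
\begin{equation}\label{eq:shell}
r^p\int_{c/r\leq t(z)\leq c'/r}|M_z|^{p-2}dz\asymp rA_p(r^{-1}).
\end{equation}

We say that $z$ is \emph{$D$-central} in $C_\xi$ if $z\in C_\xi\subset z+DM_z$. The next lemma collects facts familiar from the theory of cap coverings \cite{ELR70,BL88,AAFM22}. For John's theorem, the Rogers--Shephard inequality and the other standard facts of convexity used below, see \cite{Sch14}.

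\begin{lemma}\label{lem:caps}
Let $|\xi|\geq2$ and let $z$ be an interior point of $K$.
\begin{enumerate}
\item[(a)] We have $|P_z|\asymp|M_z|^{-1}$ and $\sigma(C_\xi)\asymp|\xi||C_\xi|$.
\item[(b)] If $z\in C_\xi$, then $t(z)\leq|\xi|^{-1}$ and $|M_z|\leq2|C_\xi|$. If $z$ is $D$-central, then also $t(z)\gtrsim_D|\xi|^{-1}$ and $|M_z|\geq D^{-n}|C_\xi|$.
\item[(c)] If $y\in C_\xi$ and $0<\varepsilon\leq1$, then the $\frac{4n}{\varepsilon}$-central points of $C_\xi$ within distance $2\Lambda\varepsilon$ of $y$ form a set of measure $\gtrsim_\varepsilon|C_\xi|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The polar body $M_z^\circ$ is the convex hull of $P_z\cup(-P_z)$, so $P_z\subset M_z^\circ\subset P_z-P_z$. The Rogers--Shephard inequality gives $|P_z-P_z|\leq4^n|P_z|$, and John's theorem gives $|M_z||M_z^\circ|\asymp1$. This proves the first part of (a).

A line parallel to $\xi$ meets $C_\xi$ in a segment of length at most $|\xi|^{-1}$ with one endpoint on $\partial K$. Therefore $|C_\xi|\leq|\xi|^{-1}\sigma(C_\xi)$. If $y_0\in K$ satisfies $\ell_\xi(y_0)=0$ and $\theta=(2\Lambda|\xi|)^{-1}$, then $(1-\theta)y_0+\theta B\subset C_\xi$. A convex body that contains a ball of radius $\theta$ has surface area at most $\frac n\theta$ times its volume, and (a) follows.

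If $z\in C_\xi$, then $t(z)\leq1/h(\xi)\leq|\xi|^{-1}$, and at least half of $z+M_z$ lies in $C_\xi$. If $z$ is $D$-central, then the symmetric convex body $DM_z$ contains a ball of radius $\theta$, and so contains $\theta B$. By \eqref{eq:M}, $t(z)\geq\theta/(D\Lambda)$. This proves (b).

For (c), John's theorem provides an ellipsoid $\mathcal E$ centered at the origin and a point $q$ with $q+\mathcal E\subset C_\xi\subset q+n\mathcal E$. Put $q'=(1-\varepsilon)y+\varepsilon q$. Then $q'+\varepsilon\mathcal E$ lies in $C_\xi$ and within distance $2\Lambda\varepsilon$ of $y$. For $z\in q'+\frac\varepsilon2\mathcal E$ we have $\frac\varepsilon2\mathcal E\subset M_z$, and hence $C_\xi-z\subset2n\mathcal E\subset\frac{4n}{\varepsilon}M_z$.
\end{proof}

\subsection{The lower bound}

Since $\ell_\xi\geq0$ on $K$, a test function of $\ell_\xi$ can be positive on $K$ and still have many vanishing moments.

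\begin{lemma}\label{lem:lower}
Let $1\leq p<\infty$ and let $N\geq0$ be an integer. For $r\geq2$,
$$rA_p(r^{-1})\lesssim_N\int_{|\xi|\leq r}|\widehat\sigma(\xi)|^p
\left(\frac{|\xi|}{r}\right)^Nd\xi.$$
\end{lemma}

\begin{proof}
Let $\frac{1}{4\Lambda r}\leq t(z)\leq\frac{1}{2\Lambda r}$. The body $P_z$ lies in $t(z)^{-1}B$ and contains a point of length at least $(\Lambda t(z))^{-1}$. Contracting $P_z$ toward that point by the factor $\frac{1}{4\Lambda}$, we see that a fixed proportion of $P_z$ lies in the annulus $\mathcal A=\{r\leq|\xi|\leq4\Lambda r\}$. By Lemma~\ref{lem:caps},
$$|M_z|^{p-2}\lesssim\int_{P_z\cap\mathcal A}|C_\xi|^{p-1}d\xi.$$
Integrating in $z$ and using \eqref{eq:shell} and Fubini's theorem, we obtain
\begin{equation}\label{eq:caplower}
rA_p(r^{-1})\lesssim r^p\int_{\mathcal A}|C_\xi|^pd\xi
\lesssim\int_{\mathcal A}\sigma(C_\xi)^pd\xi.
\end{equation}

Choose a strictly positive Schwartz function $k$ on $\R$ whose Fourier transform is supported in $I=[-\frac{1}{4\Lambda},\frac{1}{4\Lambda}]$. Let $P$ be the monic orthogonal polynomial of degree $N+n$ for the weight $k$. The moments of $Pk$ of order less than $N+n$ vanish, and $Pk$ is positive to the right of the largest zero of $P$. A suitable multiple $g$ of a translate of $Pk$ is therefore nonnegative on $[0,\infty)$ and at least one on $[0,1]$, while $\widehat g$ is supported in $I$ and $|\widehat g(\tau)|\lesssim|\tau|^{N+n}$. By Fourier inversion and H\"older's inequality,
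$$\sigma(C_\xi)^p\leq\left(\int g(\ell_\xi(y))d\sigma(y)\right)^p
\lesssim\int_I|\tau|^{N+n}|\widehat\sigma(\tau\xi)|^pd\tau.$$
Insert this in \eqref{eq:caplower} and substitute $\eta=\tau\xi$. The Jacobian absorbs $|\tau|^n$, and $|\tau|r\leq|\eta|\leq r$ on the domain of integration. The lemma follows.
\end{proof}

\subsection{The nonstationary estimate}

\begin{lemma}\label{lem:nonstat}
Let $L\supset B$ be a convex body with smooth boundary, surface measure $\sigma_L$ and outer normal $\nn$. Let $D\geq1$, and let $b$ on $\R^n$ and $F$ on $S^{n-1}$ be bounded Lipschitz functions. Let $Z\subset DB$, and let $\{\gamma_\eta\}_{\eta\in Z}$ be functions on $\R$ whose derivatives of each order, including zero, are uniformly bounded. Suppose that whenever $y\in\partial L$ and $\gamma_\eta(y\cdot\eta)\neq0$, we have $|y|\leq D$ and there are points $y^\pm\in L\cap DB$ with $\pm(y^\pm-y)\cdot\eta\geq\frac14$. For $\lambda\geq1$ put
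$$E(\eta)=\int e^{-2\pi i\lambda y\cdot\eta}
\gamma_\eta(y\cdot\eta)b(y)F(\nn(y))d\sigma_L(y).$$
Then for $2\leq p<\infty$,
$$\int_Z|E(\eta)|^pd\eta\lesssim\lambda^{2-p-n}.$$
The constant depends only on $n$, $p$, $D$ and the bounds on $b$, $F$ and $\gamma_\eta$.
\end{lemma}

\begin{proof}
Let $H\geq0$ be the sum of the principal curvatures of $\partial L$. By convexity, the derivative of $\nn$ has norm at most $H$. Let $m$ be the restriction of $(1+H)\sigma_L$ to $2DB$. We claim that
\begin{equation}\label{eq:ball}
m(y_0+\rho B)\lesssim\rho^{n-2}\quad\text{for }y_0\in\R^n\text{ and }0<\rho\leq1.
\end{equation}
Monotonicity of the surface area of convex bodies gives $\sigma_L(y_0+2\rho B)\lesssim\rho^{n-1}$. We may assume that $|y_0|\leq3D$. Take a smooth $\varphi\geq0$, equal to one on $y_0+\rho B$ and supported in $y_0+2\rho B$, with $|\nabla\varphi|\lesssim\rho^{-1}$. Since $B\subset L$, we have $y\cdot\nn\geq1$ on $\partial L$. The first variation formula gives
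$$\int\varphi H\,d\sigma_L\leq\int\varphi H\,y\cdot\nn\,d\sigma_L
=\int\dv_{\partial L}(\varphi y)\,d\sigma_L\lesssim\rho^{n-2}.$$
This proves \eqref{eq:ball}, which also shows that $m$ has bounded total mass.

Let $\mu$ be a complex measure with $|\mu|\leq m$. Its mollification at a scale comparable to $\lambda^{-1}$ has $L^1$ norm $O(1)$ and, by \eqref{eq:ball}, $L^\infty$ norm $O(\lambda^2)$. Plancherel's theorem gives $\int_{|\xi|\leq D\lambda}|\widehat\mu|^2\lesssim\lambda^2$. As $\widehat\mu$ is bounded,
\begin{equation}\label{eq:mu}
\int_{DB}|\widehat\mu(\lambda\eta)|^pd\eta\lesssim\lambda^{2-n}.
\end{equation}

Write $\Pi_v\eta=\eta-(\eta\cdot v)v$, and suppose that $y\in\partial L$ and $\gamma_\eta(y\cdot\eta)\neq0$. Choose the sign for which $\pm\eta\cdot\nn(y)\geq0$. Since $(y^\pm-y)\cdot\nn(y)\leq0$,
$$\tfrac14\leq\pm(y^\pm-y)\cdot\eta\leq2D|\Pi_{\nn}\eta|.$$
Choose a smooth function $\theta$ on $\R$ with $\theta(u)=u^{-1}$ for $u\geq(8D)^{-2}$, and a smooth $\chi$ supported in $2DB$ and equal to one on $DB$. Set
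$$G_\eta(y,v)=\gamma_\eta(y\cdot\eta)\,\theta(|\Pi_v\eta|^2)\,\eta,
\qquad
X_\eta=\chi\,b\,F(\nn)\,\Pi_{\nn}G_\eta(y,\nn).$$
Then $X_\eta$ is a Lipschitz tangent field on $\partial L$ with $X_\eta\cdot\eta=\gamma_\eta(y\cdot\eta)bF(\nn)$. By the divergence theorem,
$$E(\eta)=\frac{1}{2\pi i\lambda}\int e^{-2\pi i\lambda y\cdot\eta}
\dv_{\partial L}X_\eta\,d\sigma_L.$$

It remains to remove the dependence of the amplitude on $\eta$. The functions $G_\eta$ are smooth in $(y,v)$, uniformly in $\eta$, on bounded subsets of $\R^{2n}$. After multiplication by a fixed cutoff equal to one near $2DB\times B$, we expand them in Fourier series on a fixed cube:
$$G_\eta(y,v)=\sum_{k\in\mathbb Z^{2n}}\sum_{j=1}^n
c_{k,j}(\eta)w_k(y,v)e_j,
\qquad|c_{k,j}(\eta)|\lesssim(1+|k|)^{-2n-2}.$$
Here the $w_k$ are the exponentials and the $e_j$ are the coordinate vectors. The measures
$$\mu_{k,j}=\dv_{\partial L}\big(\chi\,b\,F(\nn)\,w_k(y,\nn)\,\Pi_{\nn}e_j\big)\sigma_L$$
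do not depend on $\eta$ and satisfy $|\mu_{k,j}|\lesssim(1+|k|)m$. We have
$$|E(\eta)|\lesssim\lambda^{-1}\sum_{k,j}(1+|k|)^{-2n-2}
|\widehat{\mu_{k,j}}(\lambda\eta)|,$$
and Minkowski's inequality and \eqref{eq:mu} finish the proof.
\end{proof}

We now apply the lemma to every cap, each in its own affine coordinates.

\begin{proposition}\label{prop:upper}
Let $2\leq p<\infty$, let $f$ be bounded and Lipschitz on $\R^n$, and let $U$ be the closed $\varrho$-neighborhood of $\supp f$, where $\varrho>0$. For a sufficiently small $c=c(n,\Lambda,\varrho)>0$, put $Q(1)=1$ and
$$Q(r)=r^p\int_{U\cap\{c/r\leq t(z)\leq1/r\}}|M_z|^{p-2}dz
\quad\text{for }r\geq2.$$
Then for $R=2,4,8,\ldots$,
$$\|\widehat{f\sigma}\|_{L^p(R\leq|\xi|\leq2R)}
\lesssim_{f,\varrho}\sum_{r=1,2,4,\ldots,R}
\left(\frac rR\right)^{1-\frac2p}Q(r)^{\frac1p}.$$
\end{proposition}

\begin{proof}
We may assume that $\partial K$ is smooth. Indeed, $K$ is a Hausdorff limit of smooth convex bodies lying between $B$ and $2\Lambda B$. Their surface measures converge weakly to $\sigma$, and their functions $t(z)$ and $|M_z|$ converge pointwise. Both sides of the inequality therefore pass to the limit by dominated convergence.

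Choose a smooth $\beta_0$ equal to one on $(-\infty,\frac12]$ and to zero on $[\frac34,\infty)$. Then $\beta(u)=\beta_0(u)-\beta_0(2u)$ is supported in $[\frac14,\frac34]$. Let $R\leq|\xi|\leq2R$. Since $\ell_\xi+\ell_{-\xi}\geq2R$, we have
\begin{equation}\label{eq:partition}
1=\prod_\pm\big(1-\beta_0(2\ell_{\pm\xi/R})\big)
+\sum_\pm\Big(\beta_0(\ell_{\pm\xi})
+\sum_{\lambda=2,4,\ldots,R/2}\beta(\ell_{\pm\xi/\lambda})\Big).
\end{equation}
Insert this in the integral defining $\widehat{f\sigma}(\xi)$. To the first term we apply Lemma~\ref{lem:nonstat} with $L=K$, $\lambda=R$ and $\eta=\xi/R$, taking for $y^\pm$ points of $K$ at which $\ell_{\pm\eta}$ vanishes. The $L^p$ norm in $\xi$ of this contribution is $O(R^{\frac2p-1})$, which is the term $r=1$.

By symmetry it is enough to treat the plus sign in the remaining terms. For $\lambda=2,4,\ldots,\frac R2$, define
$$E_\lambda(\zeta)=\int e^{-2\pi i\lambda y\cdot\zeta}
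\beta(\ell_\zeta(y))f(y)d\sigma(y),$$
and define $E_1$ in the same way with $\beta_0$ in place of $\beta$. The corresponding contribution to $\widehat{f\sigma}(\xi)$ is $E_\lambda(\xi/\lambda)$. With $r=R/\lambda\geq2$, it suffices to prove that
\begin{equation}\label{eq:layer}
\int_{r\leq|\zeta|\leq2r}|E_\lambda(\zeta)|^pd\zeta
\lesssim\lambda^{2-p-n}Q(r).
\end{equation}

Put $\varepsilon=\min\{1,\frac{\varrho}{2\Lambda}\}$ and $D=\frac{4n}{\varepsilon}$. Let $Z_z$ be the set of $\zeta$ with $r\leq|\zeta|\leq2r$ for which $z$ is $D$-central in $C_\zeta$. By Lemma~\ref{lem:caps}(b), this set is empty unless $c/r\leq t(z)\leq1/r$. We claim that
\begin{equation}\label{eq:cell}
\int_{Z_z}|E_\lambda(\zeta)|^pd\zeta
\lesssim\lambda^{2-p-n}r^p|M_z|^{p-1}.
\end{equation}
For $\lambda=1$ this holds because $|E_1(\zeta)|\lesssim\sigma(C_\zeta)\lesssim r|M_z|$ on $Z_z$, and $Z_z\subset P_z$.

For $\lambda\geq2$, choose a linear map $T$ with $TB\subset M_z\subset\sqrt n\,TB$. Then $|\det T|\asymp|M_z|$ and $\|T\|\lesssim1$, and \eqref{eq:mono} gives $\|T^{-1}\|\lesssim r$. Let $L=T^{-1}(K-z)\supset B$ and $\eta=T^*\zeta$. For $\zeta\in Z_z$ we have $|\eta|\leq1$ by \eqref{eq:M}. Under the substitution $y\mapsto z+Ty$, the measure $\sigma$ becomes
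$$r|\det T|\,F(\nn)\,\sigma_L,\qquad F(v)=r^{-1}|(T^*)^{-1}v|.$$
The functions $F$ and $b(y)=f(z+Ty)$ have bounded Lipschitz norms. The cutoff becomes $\gamma_\eta(y\cdot\eta)$ with $\gamma_\eta(u)=\beta(\ell_\zeta(z)-u)$. Centrality says that $T^{-1}(C_\zeta-z)\subset D\sqrt n\,B$. The cap $C_\zeta$ contains a point with $\ell_\zeta=0$ and, since $\ell_\zeta(0)\geq2$, a point with $\ell_\zeta=1$. Their images serve as $y^+$ and $y^-$. Lemma~\ref{lem:nonstat} now gives \eqref{eq:cell}, because $d\zeta=|\det T|^{-1}d\eta$.

If $E_\lambda(\zeta)\neq0$, then $C_\zeta$ meets $\supp f$. Parts (b) and (c) of Lemma~\ref{lem:caps} then give
$$\int_{\{z\in U:\,\zeta\in Z_z\}}\frac{dz}{|M_z|}\gtrsim1.$$
Multiply by $|E_\lambda(\zeta)|^p$ and integrate in $\zeta$. Fubini's theorem and \eqref{eq:cell} yield \eqref{eq:layer}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:norm}}

\begin{proof}
The right side of \eqref{eq:norm} is comparable to $\sum r^{1+s}A_p(r^{-1})$, summed over dyadic $r$ with $2\leq r\leq R$. Apply Proposition~\ref{prop:upper} with $f=1$, so that $Q(r)\asymp rA_p(r^{-1})$ for $r\geq2$ by \eqref{eq:shell}. For dyadic $R'\geq2$,
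$$(R')^{\frac sp}\|\widehat\sigma\|_{L^p(R'\leq|\xi|\leq2R')}
\lesssim\sum_{r\leq R'}\left(\frac{r}{R'}\right)^{\frac{p-2-s}{p}}
\big(r^sQ(r)\big)^{\frac1p}.$$
Since $s<p-2$, the right side is a convolution with a summable sequence. Young's inequality gives the upper bound in \eqref{eq:norm}, as the ball $|\xi|\leq2$ and the term $r=1$ contribute $O(1)$ and $A_p(\frac12)\asymp1$.

For the lower bound, take $N>|s|$ in Lemma~\ref{lem:lower}, multiply by $r^s$ and sum. The sum of $r^s(|\xi|/r)^N$ over dyadic $r\geq\max\{2,|\xi|\}$ is $O((1+|\xi|)^s)$, which proves \eqref{eq:norm}. Taking $s=0$ and letting $R\to\infty$ gives the last assertion.
\end{proof}

\section{Proof of the synthesis criterion}

A density can change sign inside a cap, so positivity is no longer available. We test it on smaller sets, which are adapted to the surface and obey a covering lemma. For $x\in\partial K$, $0<t\leq\frac12$ and $\varepsilon>0$, put
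$$N_\varepsilon(x,t)=\partial K\cap(x+\varepsilon M(x,t)).$$
The next lemma is a boundary version of the engulfing property of Macbeath regions \cite{ELR70}.

\begin{lemma}\label{lem:patch}
The following hold with constants independent of $\varepsilon$.
\begin{enumerate}
\item[(a)] If $\varepsilon\leq1$, the radial projection of $x+\varepsilon M(x,t)$ to $\partial K$ lies in $N_{4\varepsilon}(x,t)$.
\item[(b)] We have $\sigma(N_\varepsilon(x,t))\lesssim\varepsilon^{n-1}a(x,t)$, and the reverse inequality holds if $\varepsilon\leq1$.
\item[(c)] If $y\in N_{1/2}(x,t)$, then $\frac12M(x,t)\subset M(y,t)\subset\frac32M(x,t)$. For every $y\in\partial K$,
$$\int_{\{x:\,y\in N_{1/2}(x,t)\}}\frac{d\sigma(x)}{a(x,t)}\lesssim1.$$
\item[(d)] If $\varepsilon\leq\frac12$, $t'\leq t$ and $N_\varepsilon(y,t')$ meets $N_\varepsilon(x,t)$, then $N_\varepsilon(y,t')\subset N_{13\varepsilon}(x,t)$.
\end{enumerate}
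\end{lemma}

\begin{proof}
Write $M=M(x,t)$, and let $w\in\varepsilon M$ with $\varepsilon\leq1$. By \eqref{eq:M}, $\ell_\xi(x+w)\geq-\varepsilon th(\xi)$ for all $\xi$, and $\ell_\xi(x+w)\leq\varepsilon th(\xi)$ when $\xi$ is an outer normal at $x$. Hence $x+w=(1-u)y$ with $y\in\partial K$ and $|u|\leq\varepsilon t$. Since $tx\in M$, we have $y-x=\frac{w+ux}{1-u}\in4\varepsilon M$, which is (a).

The same computation gives $|\varepsilon M|\lesssim\varepsilon t\,\sigma(N_{4\varepsilon}(x,t))$, and the lower bound in (b) follows. For the upper bound, $\sigma(N_\varepsilon(x,t))$ is at most the surface area of $\varepsilon M$. This is at most $n|\varepsilon M|/(\varepsilon t)$ because $\varepsilon tB\subset\varepsilon M$.

If $y\in N_{1/2}(x,t)$, then \eqref{eq:M} gives
\begin{equation}\label{eq:compare}
\tfrac12\ell_\xi((1-t)x)\leq\ell_\xi((1-t)y)\leq\tfrac32\ell_\xi((1-t)x)
\quad\text{for all }\xi.
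\end{equation}
This proves the inclusions in (c). They imply that $x\in N_1(y,t)$ and $a(x,t)\asymp a(y,t)$, so the integral bound follows from (b). Finally, if $q$ is a common point of the two sets in (d), then (c) and \eqref{eq:mono} give
$$M(y,t')\subset2M(q,t')\subset4M(q,t)\subset6M(x,t),$$
and (d) follows.
\end{proof}

Let $T_{x,t}$ be the positive definite matrix that maps $B$ onto the John ellipsoid of $M(x,t)$. It depends continuously on $(x,t)$, and $T_{x,t}B\subset M(x,t)\subset\sqrt n\,T_{x,t}B$. Fix a smooth $\varphi$ supported in $B$, with $0\leq\varphi\leq1$ and $\varphi=1$ on $\frac12B$. For $0<\varepsilon\leq\frac18$, put
$$\varphi_{x,t}(y)=\varphi\big(\varepsilon^{-1}T_{x,t}^{-1}(y-x)\big).$$
By Lemma~\ref{lem:patch}(b), $\int\varphi_{x,t}d\sigma\asymp\varepsilon^{n-1}a(x,t)$. The following estimate is of Paley type. Related Fourier inequalities, with powers of $|M_z|$ as weights, are studied in \cite{BP26}.

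\begin{lemma}\label{lem:test}
If $2\leq p<\infty$ and $\mu$ is a finite complex measure supported in $K$, then
$$\int_0^{1/2}\!\!\int_{\partial K}\left|\int\varphi_{x,t}\,d\mu\right|^p
\frac{d\sigma(x)\,dt}{t^2a(x,t)^2}\lesssim_\varepsilon\|\widehat\mu\|_p^p.$$
\end{lemma}

\begin{proof}
Put $\Phi_{x,t}=\varphi_{x,t}-\varphi_{x,t}(\cdot-tx)$. If $\xi$ is an outer normal at $x$, then $\ell_\xi\leq-(1-\varepsilon)th(\xi)<0$ on the support of the second term. That support is therefore disjoint from $K$, and $\int\varphi_{x,t}d\mu=S\widehat\mu(x,t)$, where
$$Su(x,t)=\int u(\xi)\overline{\widehat{\Phi_{x,t}}(\xi)}\,d\xi.$$
Since $\|\widehat{\Phi_{x,t}}\|_1\leq2\|\widehat\varphi\|_1$, the operator $S$ is bounded on $L^\infty$. By the Riesz--Thorin theorem it suffices to prove that $S$ maps $L^2(\R^n)$ to $L^2$ of the measure in the statement.

For $\tau\geq0$, the set $(1+\tau)x+\varepsilon M(x,t)$ has volume at most $ta(x,t)$, and its radial projection lies in $N_{1/2}(x,t)$ by Lemma~\ref{lem:patch}(a). The Cauchy--Schwarz inequality and Lemma~\ref{lem:patch}(c) give
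\begin{equation}\label{eq:bessel}
\int_{\partial K}\left(\int_{(1+\tau)x+\varepsilon M(x,t)}|w|\right)^2
\frac{d\sigma(x)}{ta(x,t)^2}\lesssim\|w\|_2^2.
\end{equation}
Fix $t$ and write $u=\widehat{v_1}+\widehat{v_2}$, where $\widehat{v_1}$ is the restriction of $u$ to $|\xi|\leq t^{-1}$. Then $v_2=\dv X$ with $\widehat X=\xi\,\widehat{v_2}/(2\pi i|\xi|^2)$, and
$$Su(x,t)=-\int_0^t\!\!\int x\cdot\nabla v_1(y)\,\varphi_{x,t}(y-\tau x)\,dy\,d\tau
-\int X\cdot\nabla\Phi_{x,t}.$$
By \eqref{eq:mono}, $|\nabla\varphi_{x,t}|\lesssim_\varepsilon t^{-1}$. Thus \eqref{eq:bessel} gives
\begin{align*}
\int_{\partial K}|Su(x,t)|^2\frac{d\sigma(x)}{ta(x,t)^2}
&\lesssim_\varepsilon t^2\|\nabla v_1\|_2^2+t^{-2}\|X\|_2^2\\
&\lesssim\int|u(\xi)|^2\min\{t|\xi|,(t|\xi|)^{-1}\}^2d\xi.
\end{align*}
Integration against $\frac{dt}{t}$ proves the $L^2$ bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:synthesis}]
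For $f\in L^1(\sigma)$, define
$$f_{\varepsilon,t}(x)=\frac{\int\varphi_{x,t}f\,d\sigma}{\int\varphi_{x,t}\,d\sigma}
\quad\text{and}\quad
\Omega_\varepsilon f(x)=\sup_{0<t\leq1/2}|f_{\varepsilon,t}(x)-f(x)|.$$
The maximal operator $f\mapsto\sup_t|f_{\varepsilon,t}|$ is of weak type $(1,1)$, uniformly in $\varepsilon$. To see this, cover a compact subset of the set where it exceeds $\alpha$ by finitely many sets $N_\varepsilon(x,t)$ on which $|f|$ has average $\gtrsim\alpha$. Select disjoint ones in order of decreasing $t$. By Lemma~\ref{lem:patch}(d), the corresponding sets $N_{13\varepsilon}(x,t)$ still cover, and by Lemma~\ref{lem:patch}(b) their total measure is $O(\alpha^{-1}\|f\|_1)$.

The support of $\varphi_{x,t}$ has diameter $O(\varepsilon)$, so $\Omega_\varepsilon f\to0$ uniformly as $\varepsilon\to0$ when $f$ is continuous. By density and the weak type bound, $\Omega_\varepsilon f\to0$ in measure for every $f\in L^1(\sigma)$. On the other hand,
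$$\left|\int\varphi_{x,t}f\,d\sigma\right|
\gtrsim_\varepsilon a(x,t)\big(|f(x)|-\Omega_\varepsilon f(x)\big)_+,$$
and Lemma~\ref{lem:test} gives
$$\int\big(|f|-\Omega_\varepsilon f\big)_+^pW_p\,d\sigma
\lesssim_\varepsilon\|\widehat{f\sigma}\|_p^p.$$
If the right side is finite, then $|f|\leq\Omega_\varepsilon f$ almost everywhere on $\{W_p=\infty\}$. Letting $\varepsilon\to0$ shows that $f=0$ almost everywhere on that set. If $f$ is continuous and $f(x_0)\neq0$, then for small $\varepsilon$ the function $|f|-\Omega_\varepsilon f$ has a positive lower bound near $x_0$, so $W_p$ is integrable there. This proves (a).

For (b), choose an open set $O\subset\R^n$ containing $\supp f$ with $\int_OW_p\,d\sigma<\infty$, and extend $f$ to a Lipschitz function with compact support in $O$. Choose $\varrho$ so that the closed $2\varrho$-neighborhood of this support lies in $O$. In the notation of Proposition~\ref{prop:upper}, if $(1-t)x\in U$ and $t\leq\varrho/\Lambda$, then $x\in O$. Summing over dyadic $r$,
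$$\sum_rQ(r)\lesssim_\varrho1+\int_OW_p\,d\sigma<\infty.$$
Since $p>2$, that proposition and Young's inequality give $\widehat{f\sigma}\in L^p(\R^n)$.
\end{proof}

\section{The Fourier ratio of a convex surface}

For planar convex domains, Seeger and Ziesler \cite{SZ01} related $L^1$ norms of Fourier transforms to the number of flat pieces of the boundary. We use the same principle, with the sets $N_\varepsilon(x,t)$ as the pieces.

\begin{proof}[Proof of Theorem~\ref{thm:ratio}]
The mollification of $\sigma$ at scale $R^{-1}$ has integral comparable to one, is $O(R)$, and is supported on a set of measure $O(R^{-1})$. The denominator of the Fourier ratio is therefore comparable to $R^{\frac12}$. Since $|\widehat\psi|\geq\frac12$ near the origin, Lemma~\ref{lem:lower} with $p=1$ gives the lower bound for $\FR(R)$.

Suppose that $n\leq3$. By \eqref{eq:mono} we have $A_1(t/2)\lesssim A_1(t)$, and $\widehat\psi$ decays rapidly. The upper bound will thus follow from
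\begin{equation}\label{eq:L1}
\int_{|\xi|\leq R}|\widehat\sigma|\lesssim RA_1(R^{-1})\log R.
\end{equation}
Put $t=R^{-1}$, $\varepsilon=\frac18$ and $\delta=\varepsilon/(26\sqrt n)$, and choose a maximal disjoint family of sets $N_\delta(x_i,t)$. By Lemma~\ref{lem:patch}, there are $O(A_1(t))$ of them, and at each point of $\partial K$ one of the functions $\varphi_i=\varphi_{x_i,t}$ equals one. Call $i$ and $j$ adjacent if the supports of $\varphi_i$ and $\varphi_j$ meet on $\partial K$. In that case $M(x_i,t)\subset3M(x_j,t)$, and a comparison of areas shows that each index has $O(1)$ adjacent indices. Let $\chi_i=\varphi_i\prod(1-\varphi_j)$, with the product over adjacent $j<i$. Then $\sum\chi_i=1$ on $\partial K$, and it suffices to prove that $\int_{|\xi|\leq R}|\widehat{\chi_i\sigma}|\lesssim R\log R$.

Fix $i$ and write $x=x_i$. Compose $T_{x,t}$ with a rotation to obtain a map $T$ with $TB=T_{x,t}B$ and $tT^{-1}x=de_n$, where $1\leq d\leq\sqrt n$. The function $\chi(y)=\chi_i(x+Ty)$ has bounded derivatives and is supported in $\frac18B$. The body $T^{-1}(K-x)$ contains $-de_n+B$ and has the origin on its boundary. On $\supp\chi$, this boundary is therefore the graph of a concave function $\phi$ with $|\phi(u)|\leq d$ for $|u|<1$. In particular $\nabla\phi$ is bounded and has bounded variation on $\{|u|\leq\frac14\}$, with uniform bounds.

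Let $\|v\|_*=t|(T^*)^{-1}v|$, so that $\|v\|_*\leq\sqrt n|v|$, and put $J(q)=\|(-q,1)\|_*$. The substitution $\eta=(\eta',\eta_n)=T^*\xi$ gives
\begin{equation}\label{eq:chart}
\int_{|\xi|\leq R}|\widehat{\chi_i\sigma}|
=R\int_{\|\eta\|_*\leq1}
\left|\int e^{-2\pi iu\cdot\eta'}b_1(u)J(\nabla\phi(u))du\right|d\eta,
\end{equation}
where $b_1(u)=\chi(u,\phi(u))e^{-2\pi i\eta_n\phi(u)}$. On the domain of integration, $|\eta_n|\leq t|\xi\cdot x|\leq\Lambda$ and $|\eta'|\lesssim R$. Moreover, $\eta'$ lies in a bounded dilate of the ellipsoid $\{q:\|(q,0)\|_*\leq1\}$. Let $l\gtrsim1$ be the shortest semiaxis of this ellipsoid. Then $J$ has Lipschitz constant at most $l^{-1}$, so
$$b_1J(\nabla\phi)=J(0)b_1+l^{-1}b_2,$$
where $\nabla b_1$ and $b_2$ are uniformly bounded and of uniformly bounded variation.

A bounded function $b$ of bounded variation satisfies $\|b(\cdot+w)-b\|_2^2\lesssim|w|$, and hence $\int_{|\eta'|\asymp\rho}|\widehat b|^2\lesssim\rho^{-1}$. The values of $\eta'$ in \eqref{eq:chart} with $|\eta'|\asymp\rho$ occupy a set of measure $O(\min\{\rho^{n-1},l\rho^{n-2}\})$. By the Cauchy--Schwarz inequality, for $\rho\geq1$ they contribute to the integral at most a constant times
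$$\rho^{\frac{n-1}{2}}\rho^{-\frac32}
+l^{-1}(l\rho^{n-2})^{\frac12}\rho^{-\frac12}\lesssim1,$$
since $n\leq3$. The region $|\eta'|\leq1$ contributes $O(1)$. Summing over dyadic $\rho\lesssim R$ proves \eqref{eq:L1}.

It remains to identify $e=\limsup_{t\to0}\frac{\log A_1(t)}{\log(1/t)}$. We use the Hilbert metric on the interior of $K$, normalized as in \cite{Ver17}. Its upper volume entropy is $\limsup_{\rho\to\infty}\rho^{-1}\log\operatorname{Vol}(\rho)$, where $\operatorname{Vol}(\rho)$ is the Busemann volume of the metric ball of radius $\rho$ about the origin. Vernicos \cite[Theorem~1]{Ver17} proved that this entropy is at least $2\omega(K)$, with equality for $n=2,3$.

The Finsler unit ball at $z$ lies between $M_z$ and $2M_z$, so the Busemann volume element is comparable to $|M_z|^{-1}dz$. The distance from the origin to $z$ is $\frac12\log\frac{1}{t(z)}+O(1)$. Hence, for large $\rho$,
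$$\operatorname{Vol}(\rho)\asymp\int_{\exp(-2\rho)}^{1/2}A_1(t)\frac{dt}{t}.$$
Since $A_1(t)\gtrsim1$ and $A_1(t)\asymp A_1(t')$ for $t\asymp t'$, the entropy equals $2e$. The bounds for $\FR(R)$ now give the assertions about $\kappa$.
\end{proof}

\section{Convex surfaces with curvature almost everywhere}

By Alexandrov's theorem, $\partial K$ has a second order expansion at almost every point, so its Gaussian curvature $G$ is defined almost everywhere. It is the density of the absolutely continuous part of the measure that assigns to a set the area of its image under the Gauss map \cite{Sch14}. For smooth bodies under finite type hypotheses, Randol \cite{Ran69} and Svensson \cite{Sve71} connected negative powers of $G$ with maximal estimates for the Fourier transform. For averages over annuli, no regularity is needed.

\begin{proposition}\label{prop:curvature}
Let $2<p<\infty$ and $(n-3)(p-2)<2$. For every convex body,
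\begin{equation}\label{eq:decay}
\left(R^{-n}\int_{R\leq|\xi|\leq2R}|\widehat\sigma|^p\right)^{\frac1p}
=O\big(R^{-\frac{n-1}{2}}\big)\quad\text{as }R\to\infty
\end{equation}
if and only if $\int G^{1-\frac p2}d\sigma<\infty$. In every dimension, if $G^{-q}\in L^1(\sigma)$ for some $q>\frac{1}{n-1}$, then the exponents for which $\widehat\sigma\in L^p(\R^n)$ are exactly $p>\frac{2n}{n-1}$.
\end{proposition}

\begin{proof}
Put $\gamma=\frac{(n-1)(p-2)}{2}$. Let $z=(1-t)x$ and $N=N_{1/2}(x,t)$. If $\nn$ is an outer unit normal at $y\in N$, then \eqref{eq:M} and \eqref{eq:compare} give $\ell_{\nn}(z)\leq2th(\nn)\leq2\Lambda t$. Thus $P_z$ contains the cone of radius $(2\Lambda t)^{-1}$ over the Gauss image of $N$, and
$$\frac{1}{ta(x,t)}\asymp|P_z|\gtrsim t^{-n}\int_NG\,d\sigma.$$
Since $\sigma(N)\asymp a(x,t)$, Jensen's inequality gives
$$a(x,t)^{p-2}\lesssim t^\gamma
\left(\frac{1}{\sigma(N)}\int_NG\,d\sigma\right)^{1-\frac p2}
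\lesssim\frac{t^\gamma}{a(x,t)}\int_NG^{1-\frac p2}d\sigma.$$
By Lemma~\ref{lem:patch}(c), $A_p(t)\lesssim t^\gamma\int G^{1-\frac p2}d\sigma$. If this integral is finite, then $Q(r)=O(r^{1-\gamma})$ in Proposition~\ref{prop:upper} with $f=1$. The hypothesis on $p$ says that $p-1-\gamma>0$, so the sum there is $O(R^{\frac{1-\gamma}{p}})$. As $1-\gamma=n-\frac{p(n-1)}{2}$, this is \eqref{eq:decay}.

Conversely, \eqref{eq:decay} and Lemma~\ref{lem:lower}, with a large power in the weight, give $A_p(t)=O(t^\gamma)$. Let $x$ be a point with a second order expansion and principal curvatures $k_1,\ldots,k_{n-1}$, and let $\delta>0$. Near $x$, the body $K$ contains the solid tangent paraboloid with curvatures $k_j+\delta$. The point $(1-t)x$ is at distance at least $t$ from the tangent plane and at distance $O(t)$ from $x$. For small $t$, the body $M(x,t)$ therefore contains a box with one side comparable to $t$ and the others comparable to $(t/(k_j+\delta))^{\frac12}$. Letting $\delta\to0$, we obtain
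\begin{equation}\label{eq:alex}
\liminf_{t\to0}t^{-\frac{n-1}{2}}a(x,t)\gtrsim G(x)^{-\frac12}.
\end{equation}
Fatou's lemma now gives $\int G^{1-\frac p2}d\sigma<\infty$.

Finally, suppose that $G^{-q}\in L^1(\sigma)$ with $q>\frac{1}{n-1}$. Every $p$ slightly larger than $\frac{2n}{n-1}$ satisfies $\frac p2-1\leq q$ and $(n-3)(p-2)<2$. Summing \eqref{eq:decay} gives $\widehat\sigma\in L^p$ for these $p$, and then for all larger $p$ because $\widehat\sigma$ is bounded. At $p=\frac{2n}{n-1}$, the estimate \eqref{eq:alex} shows that $W_p=\infty$ almost everywhere. Theorem~\ref{thm:norm} excludes this exponent, and with it all smaller ones.
\end{proof}

In particular, the dimension threshold $\frac{2n}{n-1}$ is attained by every convex surface whose Gaussian curvature has a positive lower bound almost everywhere, whatever its edges and corners.

\begin{remark}
The criterion of Theorem~\ref{thm:synthesis} is exact for continuous densities. For integrable densities it leaves open the case in which $W_p$ is finite on a set of positive measure but is integrable on no open set. It makes no assertion about measures that are singular with respect to $\sigma$. We also do not claim equality in Theorem~\ref{thm:ratio} for $n\geq4$, or that the range of $p$ in \eqref{eq:decay} is optimal in those dimensions.
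\end{remark}

\end{document}
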